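\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\def\G{\Gamma}
\def\La{\Lambda}
\def\la{\lambda}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cB{\mathcal B}
\def\bt{\mathbin{\bar\otimes}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[W$^*$-Rigidity for Graph Products]{W$^*$-Rigidity for Right-Angled Artin Groups and Other Graph Products}
\author{Claude}
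\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cG$ be a finite graph with at least two vertices whose right-angled Artin group has finite outer automorphism group, and let $\G$ be a graph product over $\cG$ of arbitrary countably infinite groups. We prove that every group $\La$ with $L(\La)\cong L(\G)$ is again a graph product over $\cG$, and that a single unitary matches the two families of vertex algebras. This determines all groups which are W$^*$-equivalent to such a right-angled Artin group. It also shows that these Artin groups are determined, among all discrete groups, by their reduced C$^*$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

Two groups are W$^*$-equivalent if their von Neumann algebras are isomorphic. A central problem in the subject is to describe the W$^*$-equivalence class of a given group. At one extreme, the ICC amenable groups form a single class \cite{Co76}. At the other are the W$^*$-superrigid groups, whose class contains one group only; these were first constructed by Ioana, Popa and Vaes \cite{IPV13}, and examples with property (T) were given in \cite{CIOS23}. Between the extremes one finds groups for which the whole class inherits an algebraic decomposition. Chifan, de Santiago and Sinclair \cite{CdSS16} proved that a group W$^*$-equivalent to a product of non-elementary ICC hyperbolic groups is itself a product. Chifan and Ioana \cite{CI18} proved a result of the same kind for certain amalgams.

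This paper concerns graph products \cite{Gr90}. Given a graph $\cG$ with vertex set $V$ and groups $(\G_v)_{v\in V}$, the graph product is obtained from $*_v\G_v$ by making $\G_v$ and $\G_w$ commute whenever $v$ and $w$ are adjacent. When every $\G_v$ is $\mathbb Z$ one gets the right-angled Artin group $A_\cG$. Chifan, Davis and Drimbe \cite{CDD23} obtained superrigidity results for graph products of certain property (T) groups over cycles of cliques. Further classification theorems appear in \cite{BCC24,DV25}. The work closest to ours is that of Horbez and Ioana \cite{HI25}. They show that W$^*$-equivalent right-angled Artin groups with transvection-free graphs are isomorphic. For II$_1$ factors placed on a graph of girth at least $5$, with no vertex of degree less than $2$ and no separating star, they show that any isomorphism with another such graph product respects the vertex algebras up to one unitary. These theorems of \cite{HI25} assume that both algebras are given as graph products. To our knowledge, the groups W$^*$-equivalent to $A_\cG$ had not been determined even when $\cG$ is a pentagon.

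We solve this problem for all right-angled Artin groups with finite outer automorphism group, and the solution allows arbitrary infinite vertex groups. Write $\lk(v)$ for the set of neighbors of $v$, and $\st(v)=\lk(v)\cup\{v\}$. Call a finite simple graph with at least two vertices \emph{admissible} if
\begin{enumerate}
\item[(a)] $\lk(v)\not\subset\st(w)$ whenever $v\neq w$, and
\item[(b)] $V\setminus\st(v)$ spans a connected subgraph for every $v$.
\end{enumerate}
These conditions say exactly that $\mathrm{Out}(A_\cG)$ is finite \cite{La95}. Cycles of length at least $5$ are admissible, as are joins of admissible graphs and almost all finite graphs \cite{CF12}.

\begin{main}\label{A}
Let $\cG$ be admissible, let $\G$ be a graph product over $\cG$ of countably infinite groups $\G_v$, and put $M=L(\G)$. Suppose that $M=L(\La)$ for some group $\La$. Then $\La$ is the graph product over $\cG$ of subgroups $\La_v<\La$, and there is a unitary $u\in M$ with $uL(\G_v)u^*=L(\La_v)$ for all $v\in V$.
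\end{main}

Trace preserving isomorphisms between vertex algebras always extend to the graph products \cite{CF17}. Theorem \ref{A} therefore reduces the W$^*$-equivalence class of $\G$ to those of its vertex groups.

\begin{mcor}\label{B}
Let $\cG$ be admissible. A group is W$^*$-equivalent to $A_\cG$ if and only if it is a graph product over $\cG$ of countably infinite abelian groups. Also, any graph product over $\cG$ of infinite ICC W$^*$-superrigid groups is W$^*$-superrigid.
\end{mcor}

The ambiguity in the vertex groups of $A_\cG$ disappears at the level of C$^*$-algebras.

\begin{mcor}\label{C}
Let $\cG$ be admissible. If $\La$ is a discrete group with $C^*_r(\La)\cong C^*_r(A_\cG)$, then $\La\cong A_\cG$.
\end{mcor}

Non-amenable groups which are C$^*$-superrigid but not W$^*$-superrigid were recently constructed in \cite{ACF26}. By Corollaries \ref{B} and \ref{C}, almost every right-angled Artin group is such a group.

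Our starting point is the idea of \cite{CdSS16} that commutation in $\G$ can be transferred to the unknown group $\La$. One sends commuting subalgebras through the comultiplication $\Delta$ of $\La$, locates their images with a solidity theorem, and then discretizes. In \cite{CdSS16} the last step is Ioana's ultrapower technique \cite{Io12}, which produces one pair of commuting subgroups at a time. We have to transfer all the commutation relations of $\cG$ simultaneously, so we discretize in a different way. We record the positions of the algebras $\Delta(L(\G_v))$ in a matrix of projections indexed by the extension graph of $\G$. This matrix turns out to be a quantum automorphism of that graph, in the spirit of \cite{Bi03}. Although its entries need not commute, the half-spaces they define do. The atoms of the resulting abelian algebra give a unitary which straightens $\Delta$ on all vertex algebras at once. The vanishing theorem for symmetric dual cocycles of \cite{IPV13} then yields the subgroups $\La_v$.

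Two parts of the argument have classical models. Exchanging the source and target of an embedding, as in Section 3, is familiar from measure equivalence \cite{Sa09,HH22}; compare also the W$^*$-correlations of \cite{DV25}. The use of separating stars in Section 4 adapts to non-commuting projections an argument from quasi-isometric rigidity \cite{BKS08,Hu17}.

Some condition on the graph is needed in Theorem \ref{A}. For a single edge one has $L(\mathbb Z^2)\cong L(\mathbb Z)$, and for two isolated vertices one has $L(\mathbb F_2)\cong L(S_\infty*S_\infty)$ by \cite{Dy93}. We do not claim that admissibility is necessary for the decomposition of $\La$, and we do not treat amplifications or finite vertex groups.

\subsection{Notations}
Tracial von Neumann algebras are assumed to have separable predual, and their trace is denoted by $\tau$. Throughout, $\cG$, $\G$ and $M$ are as in Theorem \ref{A}. The canonical unitaries of $L(\G)$ and $L(\La)$ are $(u_g)_{g\in\G}$ and $(U_s)_{s\in\La}$. For $S\subset V$ we put $\G_S=\langle\G_v:v\in S\rangle$, $M_S=L(\G_S)$ and $S^\perp=\bigcap_{v\in S}\lk(v)$. We write $v\sim w$ for adjacency and abbreviate $V\setminus\{a\}$ to $V\setminus a$.

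\section{Preliminaries}

\subsection{Intertwining and Relative Amenability}
Let $P\subset p\cM p$ and $Q\subset\cM$ be subalgebras of a tracial von Neumann algebra. Following Popa \cite{Po06}, write $P\prec Q$ if $P$ commutes with a non-zero projection of finite trace in $p\langle\cM,e_Q\rangle p$. Write $P\prec^sQ$ if $Pz\prec Q$ for every non-zero projection $z\in P'\cap p\cM p$. Following \cite{OP10}, $P$ is \emph{amenable relative to} $Q$ if $p\langle\cM,e_Q\rangle p$ has a $P$-central positive functional which equals $\tau$ on $p\cM p$. All three relations persist when $P$ is replaced by a unital subalgebra or $Q$ is enlarged. We use the following known results.

\begin{theorem}\label{known}
Let $P$, $Q$ and $\cM$ be as above.
\begin{enumerate}
\item \cite[Lemmas 2.4 and 2.6]{DHI19} There is a largest projection $z\in P'\cap p\cM p$ with $Pz\prec^sQ$. It commutes with the normalizer of $P$, and $P(p-z)\nprec Q$. There is also a largest $z$ for which $Pz$ is amenable relative to $Q$. If $P\prec^sQ$, then $P$ is amenable relative to $Q$.
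\item \cite[Corollary F.14]{BO08} If $P\nprec Q_1$ and $P\nprec Q_2$, then some abelian subalgebra of $P$ has the same two properties.
\item \cite[Theorem A]{Va14} Suppose that $\cM=\cM_1*_{\cM_0}\cM_2$ and that $P$ is amenable relative to $\cM_1$ or $\cM_2$. Let $R$ be the algebra generated by the normalizer of $P$ in $p\cM p$. Then $P\prec\cM_0$, or $R\prec\cM_i$ for some $i\in\{1,2\}$, or $R$ is amenable relative to $\cM_0$.
\item Let $\cM=L(K)$, where $K$ is a graph product of groups, and let $S,T$ be sets of vertices. If $P\prec^sL(K_S)$ and $P\prec^sL(K_T)$, then $P\prec^sL(K_{S\cap T})$ \cite[Lemmas 2.5 and 2.7]{Va13}. The same holds for relative amenability \cite[Theorem 5.3]{BCC24}.
\end{enumerate}
\end{theorem}

For the first assertion in (4), note that the retraction $K\to K_S$ shows that $K_S\cap gK_Tg^{-1}$ is conjugate into $K_{S\cap T}$. We will apply (4) to $\G\times\G$, which is a graph product over the join of two copies of $\cG$.

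\subsection{The Extension Graph}
Condition (a) implies that $\lk(v)\ne\emptyset$ and $\st(v)\neq V$ for all $v$. It also implies that every $c\in\lk(v)$ has a neighbor outside $\st(v)$ and a non-neighbor in $\lk(v)\setminus c$. Moreover
\begin{equation}\label{stars}
\bigcap_{w\in\lk(v)}\st(w)=\{v\}\qquad\text{and}\qquad\bigcap_{w\in V}\st(w)=\emptyset .
\end{equation}
For each $a\in V$ we have $\G=\G_{V\setminus a}*_{\G_{\lk(a)}}\G_{\st(a)}$. Let $\mathcal T_a$ be the Bass--Serre tree of this splitting.

The \emph{extension graph} $X$ (cf.\ \cite{KK13}) has vertex set $\bigsqcup_v\G/\G_{\st(v)}$. The coset $g\G_{\st(v)}$ is denoted by $gv$ and is said to have \emph{type} $v$. The edges of $X$ are the pairs $\{gv,gw\}$ with $v\sim w$, so $\cG$ is a full subgraph of $X$. Links and stars in $X$ are denoted by $\Lk$ and $\St$. For $x=gv$ put $\G_x=g\G_vg^{-1}$, and write $R_x$ for the coset $g\G_{\st(v)}$ viewed as a subset of $\G$. The group $\G_x$ fixes $\St(x)$ pointwise.

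A vertex $x\in X$ of type $a$ is also a vertex of $\mathcal T_a$. Partition $\G$ according to the component of $\mathcal T_a\setminus\{x\}$ that contains $g\G_{V\setminus a}$. The parts are the \emph{sectors} of $x$, and $\G_x$ permutes them simply transitively. The sector $D_a$ of $a\in V$ which contains $1$ consists of the elements having no reduced expression that begins with a syllable from $\G_a$.

Passing from $g$ to $gt$, where $1\ne t\in\G_w$, is called a \emph{move crossing} $gw$. A move changes the sector of $x$ if and only if it crosses $x$. Since initial subwords of reduced words in $D_a$ belong to $D_a$, each sector is connected by moves. We say that $y\in X$ \emph{lies in} a sector $C$ if $R_y\subset C$.

\begin{lem}\label{geom}
Let $x,x',y\in X$.
\begin{enumerate}
\item If $y\in\St(x)$, then $R_y$ meets every sector of $x$. Otherwise $y$ lies in a sector of $x$. Adjacent vertices outside $\St(x)$ lie in the same sector.
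\item If $x\notin V$, then for some $a\in V$ the vertex $x$ lies in a sector of $a$ other than $D_a$. For this $a$ we have $V\cap\St(x)\subset\lk(a)$, and $D_a$ is contained in one sector of $x$.
\item If a non-trivial element of $\G_x$ fixes $y$, then $y\in\St(x)$. If $x\ne y$, then $\G_x\cap\G_y=\{1\}$. If $v\in V$ and $\lk(v)\subset\St(x)$, then $x=v$.
\item The set $V\setminus\St(x)$ is non-empty. The vertices lying in a given sector of $x$ span a connected subgraph of $X$.
\item Suppose $x\neq x'$, and $y$ lies both in a sector $C$ of $x$ and in a sector $C'$ of $x'$. Then some vertex of $\St(x')$ lies in $C$, or some vertex of $\St(x)$ lies in $C'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $y\in\St(x)$, then $R_y$ is $\G_x$-invariant. In general $R_y$ is connected by moves crossing only vertices of $\St(y)$. Finally, if $y\sim y'$ then $R_y\cap R_{y'}\neq\emptyset$.

(2) Let $k$ be a shortest element of $R_x$, and let $s\in\G_a$ be the first syllable of a reduced expression for $k$. Every element of $R_x$ has a reduced expression beginning with this one, so $R_x\subset sD_a$. The vertices of $V\setminus\st(a)$ lie in $D_a$, so (1) gives $V\cap\St(x)\subset\lk(a)$. No move inside $D_a$ crosses $x$, because $D_a\cap R_x=\emptyset$.

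(3) The first assertion follows from (1), since $\G_x$ acts freely on the sectors of $x$. If $\G_x\cap\G_y\ne\{1\}$, then $y\in\St(x)$, and retracting onto a vertex group shows that $x$ and $y$ have the same type. Hence $x=y$. If $\lk(v)\subset\St(x)$, then $\G_x\subset\bigcap_{w\in\lk(v)}\G_{\st(w)}=\G_v$, so $x=v$.

(4) We first check that $V\setminus\St(x)$ is non-empty and connected. For $x\in V$ this holds by admissibility. Otherwise, by (2) and (3), $V\cap\St(x)$ is a proper subset of some $\lk(a)$. Then $V\setminus\St(x)$ contains the non-empty connected set $V\setminus\st(a)$. Each of its vertices in $\lk(a)$ has a neighbor in that set, and $a$ is adjacent to one of these vertices.

By translation, every set $gV\setminus\St(x)$ is connected. The vertices lying in a sector $C$ form the union of these sets over $g\in C$. If a move $g\to gt$ inside $C$ crosses $gw$, then $gw\neq x$. By (3), the set $g\lk(w)\subset gV\cap gtV$ is then not contained in $\St(x)$. Hence the union is connected.

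(5) Suppose not. By (1) and (4), the same vertices lie in $C$ and in $C'$. Translating by an element of $C\cap R_x$, we may assume that $x=v\in V$ and $C=D_v$. Each $c\in\lk(v)$ has a neighbor in $V\setminus\st(v)$. This neighbor lies in $C'$ while $c$ does not, so $c\in\St(x')$. By (3), $x'=v$, a contradiction.
\end{proof}

The group $\G$ is ICC. Indeed, an element with finite conjugacy class commutes with a non-trivial element of each $\G_v$. By (3) it fixes every $v\in V$, so it is trivial by \eqref{stars}.

\begin{lem}\label{means}
Let $v\in V$ and $S\subset V$.
\begin{enumerate}
\item If $\G_{\lk(v)}$ preserves a mean on $\G/\G_S$, then $\lk(v)\subset S$.
\item Every $\G_{\lk(v)}$-invariant mean on $\G/\G_{\st(v)}$ gives mass $1$ to the point $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $c\in\lk(v)\setminus S$, and take $d\in\lk(v)\setminus\st(c)$. Retracting onto $\G_c*\G_d$ gives an invariant mean on $(\G_c*\G_d)/\G_d$. Let $Y$ be the set of cosets whose shortest representative begins with a letter from $\G_c$. The $\G_d$-translates of $Y$ are pairwise disjoint, and so are the $\G_c$-translates of its complement. Both groups are infinite, so both sets have mass zero. This is absurd.

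(2) The complement of $v$ is the union of the $\G_{\st(v)}$-invariant sets $Y_c=\{gv:g\notin\G_{V\setminus c}\}$, where $c\notin\st(v)$. Send $gv\in Y_c$ to the first edge of the geodesic from $\G_{V\setminus c}$ to $g\G_{V\setminus c}$ in $\mathcal T_c$. This defines a $\G_{\st(v)}$-equivariant map $Y_c\to\G/\G_{\lk(c)}$. Since $\lk(v)\not\subset\lk(c)$, part (1) shows that $Y_c$ has mass zero.
\end{proof}

\section{Carrying the Commutation Graph through the Comultiplication}

From now on $M=L(\G)=L(\La)$, and $\Delta:M\to M\bt M$ is given by $\Delta(U_s)=U_s\otimes U_s$. In this section we show that $\Delta$ sends each vertex algebra piecewise into vertex algebras, and that it respects adjacency.

The Hilbert space $H=L^2(M\bt M)$ carries three commuting representations of $\G$:
\[
\pi_0(g)\omega=\Delta(u_g)\omega,\qquad \pi_1(g)\omega=\omega(u_g^*\otimes1),\qquad \pi_2(g)\omega=\omega(1\otimes u_g^*).
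\]
We have $(\id\otimes\tau)\Delta=\tau(\cdot)1$, and $\Delta(M)(M\otimes1)$ spans a dense subspace of $H$. The same holds for the other leg. Hence \emph{any two of the $\pi_i$ form a copy of the regular representation of $\G\times\G$}, with cyclic trace vector $1$. The commutant of all three is $\Delta(M)'\cap M\bt M=\mathbb C$, because $\La$ is ICC. These properties are symmetric in the three representations, which allows us to exchange their roles.

\begin{notation}\label{setup}
Let $(\la,\rho,\nu)$ be any ordering of $\pi_0,\pi_1,\pi_2$. Identify $H$ with $L^2(\cM)$, where $\cM=N\bt M$ and $N=M$, so that $\nu$ and $\rho$ are the right regular representations on the first and second legs. Then $\la(g)=\theta(u_g)$ for an embedding $\theta:M\to\cM$. Put $\cM_S=N\bt M_S$.

For a subgroup $\Sigma<\G$, the algebra $\cB_\Sigma=(\nu(\G)\cup\rho(\Sigma))'$ is the basic construction for $N\bt L(\Sigma)\subset\cM$. Its canonical trace is given by
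\begin{equation}\label{trace}
\Tr_\Sigma(Y)=\tau\Big(\sum_{g\in\G/\Sigma}\rho(g)Y\rho(g)^*\Big)\qquad(Y\geq0).
\end{equation}
When $\Sigma=\G_S$ we write $\cB_S$ and $\Tr_S$. Objects associated with the \emph{opposite ordering} $(\rho,\la,\nu)$ carry a tilde. For example, $\tilde\cB_S=(\nu(\G)\cup\la(\G_S))'$.
\end{notation}

We will repeatedly use a simple counting principle. Let a group of unitaries in a semifinite algebra commute with a projection $e$ of finite trace and permute a family $(f_y)$ of orthogonal projections. Then $y\mapsto\Tr(ef_y)$ is a finite invariant measure, so $ef_y=0$ whenever $y$ has infinite orbit. Since $\la\times\nu$ is regular, $\cB_{\{1\}}$ contains a partition of unity which $\la(\G)$ permutes simply transitively. Thus
\begin{equation}\label{nondeg}
\theta(L(\Sigma))\nprec N\otimes1\quad\text{for every infinite subgroup }\Sigma<\G .
\end{equation}

For $x,\xi\in X$, let $E(x,\xi)$ be the supremum of all projections of finite trace in $\cB_{\G_\xi}$ which commute with $\la(\G_x)$. We have
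\[
\la(g)\rho(h)E(x,\xi)\rho(h)^*\la(g)^*=E(gx,h\xi).
\]
Moreover, $E(x,\xi)$ is central in $\la(\G_x)'\cap\cB_{\G_\xi}$, since the unitaries of this algebra permute the projections defining it.

\begin{lem}\label{orth}
If $\xi\ne\eta$, then $E(x,\xi)E(x,\eta)=0$. Consequently $\Tr_{\st(b)}(E(x,b))\le1$ for $b\in V$. This remains true for any tracial $N$ and any embedding $\theta:M\to N\bt M$ satisfying \eqref{nondeg}.
\end{lem}

\begin{proof}
Let $e\in\cB_{\G_\xi}$ and $f\in\cB_{\G_\eta}$ be projections of finite trace commuting with $\la(\G_x)$. The operator $Y=\sum_{g\in\G/\G_\xi}\rho(g)e\rho(g)^*$ belongs to $L^1(\cM)$ and commutes with $\la(\G_x)$. Put $z_n=1_{[0,n]}(Y)$. The elements of $\G_\eta$ lie in distinct cosets of $\G_\xi$, so \eqref{trace} gives
\[
\Tr_{\{1\}}(fz_nez_nf)=\Tr_{\G_\eta}\Big(fz_n\sum_{h\in\G_\eta}\rho(h)e\rho(h)^*z_nf\Big)\le n\Tr_{\G_\eta}(f)<\infty .
\]
As $fz_nez_nf$ commutes with $\la(\G_x)$, it vanishes by \eqref{nondeg}. Letting $n\to\infty$ gives $ef=0$. The trace bound now follows from \eqref{trace}.
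\end{proof}

Let $S,T\subset V$, and let $q\in\theta(M_T)'\cap\cM$ be a non-zero projection. We say that \emph{$T$ is amenable over $S$ on $q$} if $\theta(M_T)q$ is amenable relative to $\cM_S$. In this case $\cB_S$ has an $\Ad\la(\G_T)$-invariant state $\varphi$ with $\varphi(q)=1$. The next lemma lets us compose such a state with a relative amenability in the opposite direction.

\begin{lem}\label{compose}
Suppose that $T$ is amenable over $S$ on $q$, and let $b\in V$. If $\tilde\cB_T$ has an $\Ad\rho(\G_{\lk(b)})$-invariant positive functional $\psi$ with $\psi(q)>0$, then $\lk(b)\subset S$.
\end{lem}

\begin{proof}
Let $\varphi$ be a $\theta(M_T)q$-central positive functional on $q\cB_Sq$ which equals $\tau$ on $q\cM q$. Extend it by $\varphi(Y)=\varphi(qYq)$. Each $f\in\ell^\infty(\G/\G_S)$ acts on $L^2(N)\otimes\ell^2(\G)$ as a multiplication operator $\hat f\in\cB_S$. Define $\Psi(f)\in B(H)$ by
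\[
\langle\Psi(f)m,m'\rangle=\varphi(m\hat fm'^*)\qquad(m,m'\in\cM).
\]
For $0\le f\le1$ this form is positive and dominated by the inner product. So $\Psi$ is a well defined positive map, and $\Psi(1)=q$. Centrality of $\varphi$ shows that $\Psi(f)$ commutes with $\la(\G_T)$. It commutes with $\nu(\G)$ because $\hat f$ commutes with $N\otimes1$. Finally, $(1\otimes u_g)\hat f(1\otimes u_g^*)=\widehat{g\cdot f}$ gives $\rho(g)\Psi(f)\rho(g)^*=\Psi(g\cdot f)$. Thus $\psi\circ\Psi$ is a non-zero $\G_{\lk(b)}$-invariant positive functional on $\ell^\infty(\G/\G_S)$, and Lemma \ref{means}(1) applies.
\end{proof}

Fix a non-empty set $T\subset V$. For $b\in V$ let $z_b$ be the largest projection with $\theta(M_T)z_b\prec^s\cM_{V\setminus b}$. For $B\subset V$ put
\[
q_{T,B}=\prod_{b\in B}(1-z_b)\prod_{c\notin B}z_c .
\]
By Theorem \ref{known}(1), these projections are central in $\theta(M_T)'\cap\cM$, commute with $\la(\G_{T\cup T^\perp})$, and sum to $1$. By Theorem \ref{known}(4) we have $\theta(M_T)q_{T,B}\prec^s\cM_B$. In particular $q_{T,\emptyset}=0$, by \eqref{nondeg}. We write $q_{v,B}$ when $T=\{v\}$. Note that
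\begin{equation}\label{single}
q_{v,\{b\}}\le\sum_{\xi\text{ of type }b}E(v,\xi).
\end{equation}
Indeed, the right side is a projection $z\in\theta(M_v)'\cap\cM$, and $\theta(M_v)(1-z)\nprec\cM_b$.

The following solidity statement is the point at which commutation enters.

\begin{lem}\label{solid}
Suppose $q=q_{T,B}\ne0$.
\begin{enumerate}
\item If $b\in B$ and $B\not\subset\st(b)$, then $T^\perp$ is amenable over $\lk(b)$ on $q$.
\item If $b\in B$ and $B\subset\st(b)$, then $T\cup T^\perp$ is amenable over $\st(b)$ on $q$.
\item If $c\notin B\cup B^\perp$, then $T\cup T^\perp$ is amenable over $V\setminus c$ on $q$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $P=\theta(M_T)$. We have $Pq\nprec\cM_S$ whenever $B\not\subset S$.

(1) By Theorem \ref{known}(2) there is an abelian algebra $A\subset Pq$ with $A\nprec\cM_{V\setminus b}$ and $A\nprec\cM_{\st(b)}$. Apply Theorem \ref{known}(3) to $A$ and the splitting $\cM=\cM_{V\setminus b}*_{\cM_{\lk(b)}}\cM_{\st(b)}$. Only the last alternative is possible, and the algebra generated by the normalizer of $A$ contains $\theta(M_{T^\perp})q$.

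(2), (3) Write the splitting at $b$, respectively at $c$, as $\cM=\cM_1*_{\cM_0}\cM_2$, where $\cM_1=\cM_{\st(b)}$, respectively $\cM_1=\cM_{V\setminus c}$. In both cases $Pq\prec^s\cM_1$ and $Pq\nprec\cM_0$. Hence $Pq\nprec\cM_2$ by Theorem \ref{known}(1) and (4). Put $R=\theta(M_{T\cup T^\perp})$, and let $z\le q$ be a non-zero projection in $R'\cap\cM$. By Theorem \ref{known}(3) applied to $Pz$, either $Rz\prec\cM_1$ or $Rz$ is amenable relative to $\cM_0$. In either case $Rz'$ is amenable relative to $\cM_1$ for some non-zero $z'\le z$ in $R'\cap\cM$. By maximality, $Rq$ is amenable relative to $\cM_1$.
\end{proof}

\begin{theorem}\label{onevertex}
For every ordering $(\la,\rho,\nu)$ and every $x\in X$ we have $\sum_\xi E(x,\xi)=1$.
\end{theorem}

\begin{proof}
By equivariance we may assume $x=v\in V$. Fix $B$ with $q=q_{v,B}\ne0$. In view of \eqref{single}, it suffices to prove that $|B|=1$. We do this with the help of two claims.

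\begin{claim}\label{back}
Let $b\in B$. Assume either that $B\not\subset\st(b)$, or that $B$ and all sets $B'$ with $\tilde q_{b,B'}\ne0$ are cliques. Then $\tilde q_{b,\{v\}}\ne0$. Moreover, if $\st(v)$ is amenable over $S$ on $q$, then $\lk(b)\subset S$.
\end{claim}

\noindent\emph{Proof of Claim \ref{back}.}
Put $T=\lk(b)$ in the first case and $T=\st(b)$ in the second. By Lemma \ref{solid}, $\lk(v)$ is amenable over $T$ on $q$. Let $\varphi$ be an $\Ad\la(\G_{\lk(v)})$-invariant state on $\cB_T$ with $\varphi(q)=1$.

Suppose that $\varphi(\tilde q_{b,B'})>0$ and $w\in B'$. For the opposite ordering, Lemma \ref{solid} shows that $T$ is amenable over $\st(w)$ on $\tilde q_{b,B'}$. Lemma \ref{compose}, also for the opposite ordering, then gives $\lk(v)\subset\st(w)$. So $w=v$, and therefore $\varphi(\tilde q_{b,\{v\}})=1$.

By \eqref{single} and Lemma \ref{orth}, the formula $Y\mapsto\varphi(\sum_{y\in Y}\tilde E(b,y))$ defines a $\G_{\lk(v)}$-invariant mean on the vertices of type $v$. Lemma \ref{means}(2) yields $\varphi(\tilde E(b,v))=1$. The projection $q$ commutes with $\la(\G_v)$, $\rho(\G)$ and $\nu(\G)$, hence with $\tilde E(b,v)$. So $e=q\tilde E(b,v)$ is a non-zero projection. It belongs to $\tilde\cB_{\st(v)}$, has finite trace there by Lemma \ref{orth}, and commutes with $\rho(\G_{\st(b)})$. The last assertion follows from Lemma \ref{compose} with $\psi=\widetilde{\Tr}_{\st(v)}(e\,\cdot)$. \hfill$\blacksquare$

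\begin{claim}\label{clique}
The set $B$ is a clique.
\end{claim}

\noindent\emph{Proof of Claim \ref{clique}.}
Suppose that $B_0=\{b\in B:B\not\subset\st(b)\}$ is non-empty. Claim \ref{back} and Lemma \ref{solid}(3) give $\lk(b)\subset B\cup B^\perp$ for every $b\in B_0$. Hence a vertex outside $B_0$ which is adjacent to one vertex of $B_0$ is adjacent to all of them. For $b\in B_0$ the set $B_0\setminus\st(b)$ is non-empty, and no edge joins it to $V\setminus(B_0\cup\st(b))$. Condition (b) forces $V\setminus\st(b)\subset B_0$. Therefore $B_0\cup B_0^\perp=V$.

By Lemma \ref{solid}(1) and Theorem \ref{known}(4), $\lk(v)$ is amenable over $B_0^\perp$ on $q$. Let $\varphi$ be an $\Ad\la(\G_{\lk(v)})$-invariant state on $\cB_{B_0^\perp}$.

Now pass to the opposite ordering. The projections $\tilde q_{B_0,S}$ commute with all three representations, so $\tilde q_{B_0,S}=1$ for one set $S$. We have $v\in S$, because $\tilde q_{b,\{v\}}\ne0$ for $b\in B_0$. If some $c$ lay outside $S\cup S^\perp$, then $V$ would be amenable over $V\setminus c$ on $1$, by Lemma \ref{solid}(3). Lemma \ref{compose}, applied to the trace of $\cB_V=\cM$, would then show that no link contains $c$. This is false, so $S\cup S^\perp=V$.

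Since no star equals $V$, it follows that $S\not\subset\st(c)$ for every $c\in S$. In particular we can choose $c\in S\setminus v$. By Lemma \ref{solid}(1), $B_0^\perp$ is amenable over $\lk(c)$ on $1$. Lemma \ref{compose}, applied to $\varphi$, now gives $\lk(v)\subset\lk(c)$. This contradicts (a). \hfill$\blacksquare$

\smallskip
Claim \ref{clique} holds for every vertex and every ordering. So Claim \ref{back} applies to every $b\in B$. Together with Lemma \ref{solid}(2), it gives $\lk(b)\subset\st(b')$ for all $b,b'\in B$. Hence $|B|=1$.
\end{proof}

For $j=1,2$, let $P^j_{x,\xi}$ be the projection $E(x,\xi)$ for the ordering with $\la=\pi_0$ and $\rho=\pi_j$. A set appearing as an index stands for the sum over that set.

\begin{theorem}\label{magic}
The following hold for $j,k\in\{1,2\}$.
\begin{enumerate}
\item Every row and every column of $(P^j_{x,\xi})_{x,\xi\in X}$ is a partition of unity.
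\item $P^j_{x,\xi}P^j_{y,\eta}=0$ if exactly one of the relations $x\sim y$ and $\xi\sim\eta$ holds.
\item $P^j_{y,\St(\zeta)}=P^j_{\St(y),\zeta}$ for all $y,\zeta\in X$.
\item If $x\in\St(y)$, then $P^j_{x,\xi}$ and $P^k_{y,\eta}$ commute for all $\xi,\eta$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemma \ref{orth} and Theorem \ref{onevertex}, it suffices to show that $E(x,\xi)=\tilde E(\xi,x)$. We may assume that $x=v$ and $\xi=b$ belong to $V$. The projections $E(v,b)$ and $\tilde E(b,v)$ commute. So $e=E(v,b)(1-\tilde E(b,v))$ is a projection of finite trace in $\cB_{\st(b)}$ which commutes with $\la(\G_{\st(v)})$. By Lemma \ref{geom}(3), $v$ is the only vertex of $X$ with finite $\G_{\lk(v)}$-orbit. The counting principle gives $e\tilde E(b,y)=0$ for $y\ne v$. This also holds for $y=v$, so $e=0$. Thus $E(v,b)\le\tilde E(b,v)$, and equality follows by symmetry.

(2) Let $x\sim y$. The projection $E(y,\eta)=\tilde E(\eta,y)$ is a supremum of projections of finite trace in $\tilde\cB_{\G_y}$ which commute with $\rho(\G_\eta)$. The family $(E(x,\xi))_\xi$ lies in $\tilde\cB_{\G_y}$ and is permuted by $\rho(\G_\eta)$. By the counting principle and Lemma \ref{geom}(3), $E(x,\xi)E(y,\eta)=0$ for $\xi\notin\St(\eta)$. For $\xi=\eta$ the product vanishes by (1). The other half of (2) follows by passing to the opposite ordering.

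(3) By (1) and (2), both $P^j_{y,\Lk(\zeta)}$ and $P^j_{\Lk(y),\zeta}$ are equal to their product. Add $P^j_{y,\zeta}$.

(4) Let $F(y;\xi,\eta)$ be the projection onto the closed span of the $\Delta(L(\G_y))$--$L(\G_\xi\times\G_\eta)$-subbimodules of $H$ with finite right dimension. It commutes with every operator which commutes with $\pi_0(\G_y)$, $\pi_1(\G_\xi)$ and $\pi_2(\G_\eta)$. Saturating such a bimodule under $\pi_2(\G)$ gives a bimodule of finite dimension over $L(\G_\xi\times\G)$. Hence $F(y;\xi,\eta)\le P^1_{y,\xi}$, and likewise $F(y;\xi,\eta)\le P^2_{y,\eta}$.

For $y=v\in V$, multiply a projection $q_{v,\{b\}}$ for the first leg by a projection $q_{v,\{b'\}}$ for the second. These products $q$ sum to $1$, and $\Delta(M_v)q\prec^sM_b\bt M_{b'}$ by Theorem \ref{known}(4). As in \eqref{single}, the projections $F(v;\xi,\eta)$ therefore have supremum $1$. By equivariance we obtain, for every $y$,
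\[
P^1_{y,\xi}=\sum_\eta F(y;\xi,\eta),\qquad P^2_{y,\eta}=\sum_\xi F(y;\xi,\eta).
\]
This proves (4) when $x=y$.

Let $x\sim y$. If $\xi'\sim\xi$, then $P^1_{x,\xi'}$ commutes with $\pi_0(\G_y)$, $\pi_1(\G_\xi)$ and $\pi_2(\G)$, hence with $F(y;\xi,\eta)$. Otherwise $P^1_{x,\xi'}F(y;\xi,\eta)=0$ by (2). So $P^1_{x,\xi'}$ commutes with every $F(y;\xi,\eta)$. The same argument applies to $P^2_{x,\xi'}$.
\end{proof}

\section{Proofs of the Rigidity Theorems}

The main task left is to assemble the local information of Theorem \ref{magic} into a single unitary.

\begin{theorem}\label{straight}
There are a unitary $\Omega\in M\bt M$ and automorphisms $\alpha_1,\alpha_2$ of $\cG$ such that
\[
\Omega^*\Delta(M_v)\Omega\subset M_{\alpha_1(v)}\bt M_{\alpha_2(v)}\qquad\text{for all }v\in V.
\]
\end{theorem}

\begin{proof}
Fix $j\in\{1,2\}$ and drop it from the notation when possible. For a sector $C$ of $\zeta\in X$, let $P_{y,C}$ be the sum of the $P_{y,\eta}$ over the vertices $\eta$ lying in $C$. Theorem \ref{magic}(3) gives
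\begin{equation}\label{split}
\sum_CP_{y,C}=1-P_{y,\St(\zeta)}=\sum_{x\notin\St(y)}P_{x,\zeta},
\end{equation}
where $C$ runs over the sectors of $\zeta$.

\begin{claim}\label{side}
Let $C$ be a sector of $\zeta$. For $y\notin\St(x)$, the product $P_{x,\zeta}P_{y,C}$ depends on $y$ only through the sector of $x$ in which $y$ lies. For all $x$ and $y$, the two factors commute.
\end{claim}

\noindent\emph{Proof of Claim \ref{side}.}
Let $y\sim y'$ be vertices outside $\St(x)$. By Theorem \ref{magic}(2) and Lemma \ref{geom}(1), we have $P_{y',C'}P_{y,C}=0$ for every sector $C'\ne C$ of $\zeta$. Using \eqref{split} we get
\[
P_{x,\zeta}P_{y,C}=P_{x,\zeta}\sum_{C'}P_{y',C'}P_{y,C}=P_{x,\zeta}P_{y',C}P_{y,C}.
\]
The right side is symmetric in $y$ and $y'$, by Theorem \ref{magic}(4). The first assertion now follows from Lemma \ref{geom}(4).

For the second, it is enough to show that $P_{x,\zeta}P_{y,C}P_{x',\zeta}=0$ when $x\ne x'$. If $y\in\St(x)\cup\St(x')$, this follows from \eqref{split}. Otherwise, by Lemma \ref{geom}(5) and the first assertion or its adjoint, we can replace $y$ by a vertex of $\St(x)\cup\St(x')$ without changing the product. \hfill$\blacksquare$

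\smallskip
All vertices of the non-empty set $V\setminus\St(x)$ lie in the sector of $x$ containing $1$. We can therefore define projections
\[
h_{x,C}=P_{x,\zeta}P_{y,C}\quad(y\in V\setminus\St(x)),\qquad h_C=\sum_{x\in X}h_{x,C}.
\]
By \eqref{split}, the $h_C$ form a partition of unity as $C$ runs over the sectors of $\zeta$. For $v\in V$ we have $P_{v,C}=\sum_{x\notin\St(v)}h_{x,C}$. Hence
\begin{equation}\label{join}
h_C=P_{v,C}+\sum_{x\in\St(v)}h_{x,C},\qquad h_C=\bigvee_{v\in V}P_{v,C}\le\sum_{v\in V}P_{v,C}.
\end{equation}
Also $\pi_j(g)h_C\pi_j(g)^*=h_{gC}$, and $h_C$ commutes with $\pi_{3-j}(\G)$.

\begin{claim}\label{commute}
The projections $h^j_C$, for both values of $j$ and all sectors $C$, commute with each other and with all $P^k_{v,\eta}$ where $v\in V$. If $C\cap C'=\emptyset$, then $h^j_Ch^j_{C'}=0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{commute}.}
Fix $v\in V$. We check that each term in the first formula of \eqref{join} commutes with $P^k_{v,\eta}$. For $P_{v,C}$ this is Theorem \ref{magic}(4).

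If $x\sim v$, Lemma \ref{geom}(3) provides a vertex $y\in\lk(v)\setminus\St(x)$. Then both factors of $h_{x,C}=P_{x,\zeta}P_{y,C}$ commute with $P^k_{v,\eta}$.

There remains the term $h_{v,C}$. By the preceding paragraph, it commutes with $P^k_{w,\eta'}$ for all $w\in\lk(v)$ and all $\eta'$. This suffices, because Theorem \ref{magic}(3) and Lemma \ref{geom}(3) give
\[
\prod_{w\in\lk(v)}P^k_{w,\St(\eta)}=\prod_{w\in\lk(v)}P^k_{\St(w),\eta}=P^k_{v,\eta}.
\]
The second formula of \eqref{join} now shows that all the $h^j_C$ commute.

Finally, suppose that $C$ is disjoint from a sector $C'$ of $\zeta'$. By Lemma \ref{geom}(1), every vertex lying in $C$ lies in a sector of $\zeta'$ other than $C'$. Thus $P_{v,C}\le1-h_{C'}$ for all $v\in V$, and so $h_C\le1-h_{C'}$. \hfill$\blacksquare$

\begin{claim}\label{atoms}
The projections $p_g=\bigwedge_{C\ni g}h_C$, for $g\in\G$, form a partition of unity. If $v\in V$ and $g\notin R_\xi$, then $P_{v,\xi}\,p_g=0$.
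\end{claim}

\noindent\emph{Proof of Claim \ref{atoms}.}
Every $g\neq1$ lies outside some $D_a$, so by equivariance the $p_g$ are orthogonal. If $g\notin R_\xi$, Lemma \ref{geom}(2) applied to $g^{-1}\xi$ shows that $\xi$ lies in a sector $C$ with $g\notin C$. Then $P_{v,\xi}\le h_C\le1-p_g$. It remains to prove that $\sum_gp_g=1$.

For $a\in V$ and $n\ge1$, consider the vertices of $\mathcal T_a$ at distance $2n-1$ from the vertex $\G_{V\setminus a}$. Let $\mathcal C_{a,n}$ be the family of their sectors which do not contain $1$. The members of $\mathcal C_{a,n}$ are pairwise disjoint, and each member of $\mathcal C_{a,n+1}$ is contained in a member of $\mathcal C_{a,n}$. By Claim \ref{commute}, the sums $f_{a,n}=\sum_{C\in\mathcal C_{a,n}}h_C$ form a decreasing sequence of projections. A fixed vertex of $X$ lies in a member of $\mathcal C_{a,n}$ for only finitely many $n$. Hence \eqref{join} implies that $f_{a,n}\to0$ strongly.

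Represent the countably many commuting projections $h_C$ by subsets of a measure space. Almost every point selects one sector $C(\zeta)$ of each $\zeta\in X$, and any two selected sectors intersect. Call $\zeta$ \emph{bad} for $g$ if $g\notin C(\zeta)$. By the previous paragraph, at almost every point only finitely many vertices are bad for $1$. Fix such a point, and choose $g$ with as few bad vertices as possible. We must show that $g$ has none. After translating all the selected sectors, we may assume that $g=1$.

No $a\in V$ is bad. Otherwise a move from $1$ into $C(a)$, crossing $a$, would reduce the number of bad vertices. Suppose that some $\zeta\notin V$ is bad, and choose $a$ for $\zeta$ as in Lemma \ref{geom}(2). Then $C(a)=D_a$ is contained in the sector of $\zeta$ which contains $1$. So $C(a)\cap C(\zeta)=\emptyset$, a contradiction. \hfill$\blacksquare$

\smallskip
The products $p^1_gp^2_{g'}$ form a partition of unity which $\pi_1\times\pi_2$ permutes simply transitively. Choose a unit vector $\Omega$ in the range of $p^1_1p^2_1$. The vectors $\Omega(u_g^*\otimes u_{g'}^*)$ are orthonormal, so $\Omega^*\Omega=1$ in $L^1(M\bt M)$. Thus $\Omega$ is a unitary and these vectors form a basis of $H$. It follows that $p^1_gp^2_{g'}$ is the rank one projection onto $\mathbb C\,\Omega(u_g^*\otimes u_{g'}^*)$.

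By Claim \ref{commute}, for each $v\in V$ there is a unique vertex $\alpha_j(v)\in X$ with $P^j_{v,\alpha_j(v)}\Omega=\Omega$. Claim \ref{atoms} shows that $\alpha_j(v)\in V$. By Theorem \ref{magic}(1) and (2), $\alpha_j$ is injective and preserves adjacency. So it is an automorphism of the finite graph $\cG$.

Let $s\in\G_v$ and $w\in\lk(v)$. Since $s$ fixes $w$, the vector $\Delta(u_s)\Omega$ lies in the range of $P^j_{w,\alpha_j(w)}$. By Claim \ref{atoms}, we have $p^j_g\Delta(u_s)\Omega=0$ unless $g\in\G_{\st(\alpha_j(w))}$. By \eqref{stars}, the intersection of these groups over $w\in\lk(v)$ is $\G_{\alpha_j(v)}$. Therefore $\Omega^*\Delta(u_s)\Omega\in M_{\alpha_1(v)}\bt M_{\alpha_2(v)}$.
\end{proof}

We also need to know that $\Omega$ is essentially unique. Put $\Delta_2=\Delta$ and $\Delta_3=(\Delta\otimes\id)\Delta=(\id\otimes\Delta)\Delta$.

\begin{lem}\label{unique}
Let $r\in\{2,3\}$. Let $\Phi:M\to M^{\bar\otimes r}$ be unitarily conjugate to $\Delta_r$, and let $\Phi'=\Ad(z^*)\circ\Phi$ for a unitary $z\in M^{\bar\otimes r}$. Suppose that there are permutations $\beta_l,\beta'_l$ of $V$ such that, for all $v$,
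\[
\Phi(M_v)\subset M_{\beta_1(v)}\bt\cdots\bt M_{\beta_r(v)},\qquad
\Phi'(M_v)\subset M_{\beta'_1(v)}\bt\cdots\bt M_{\beta'_r(v)}.
\]
Then $\beta_l=\beta'_l$ for all $l$, and $z$ is a scalar.
\end{lem}

\begin{proof}
Fix $l$, and write $M^{\bar\otimes r}=N\bt M$ with the $l$-th leg last. The $\Delta_r(M)$--$N$-bimodule $L^2(N\bt M)$ is coarse, with cyclic vector $1$. So the proof of \eqref{nondeg} applies, and Lemma \ref{orth} holds for $\theta=\Phi$.

Put $a=\beta_l(v)$ and $b=\beta'_l(v)$. The range of $E(v,a)$ contains $L^2(N\bt M_a)$, and the range of $E(v,gb)$ contains $zL^2(N\bt M_b)(1\otimes u_g^*)$. Hence $E_N(z(1\otimes u_g^*))=0$ unless $gb=a$. Since $z\ne0$, this forces $a=b$ and $z\in N\bt M_{\st(a)}$. Letting $v$ vary and using \eqref{stars}, we get $z\in N\otimes1$. As $l$ was arbitrary, $z$ is a scalar.
\end{proof}

The last ingredient is the following result, in which $\sigma$ denotes the flip on $M\bt M$.

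\begin{theorem}[{\cite[Theorem 3.3]{IPV13}}]\label{cocycle}
Suppose that a unitary $\Omega\in L(\La)\bt L(\La)$ satisfies
\[
\sigma(\Omega)=\mu\Omega,\qquad(\Delta\otimes\id)(\Omega)(\Omega\otimes1)=\mu'(\id\otimes\Delta)(\Omega)(1\otimes\Omega)
\]
for some $\mu,\mu'\in\mathbb T$. Then $\Omega=\Delta(u^*)(u\otimes u)$ for a unitary $u\in L(\La)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\Omega,\alpha_1,\alpha_2$ from Theorem \ref{straight}, and put $\Phi=\Ad(\Omega^*)\circ\Delta$. Since $\sigma\Delta=\Delta$, Lemma \ref{unique} applies to $\Phi$ and $\sigma\Phi$. It shows that $\alpha_1=\alpha_2=:\alpha$ and $\sigma(\Omega)\in\mathbb T\Omega$.

The maps $(\Phi\otimes\id)\Phi$ and $(\id\otimes\Phi)\Phi$ are the conjugates of $\Delta_3$ by the adjoints of $(\Delta\otimes\id)(\Omega)(\Omega\otimes1)$ and $(\id\otimes\Delta)(\Omega)(1\otimes\Omega)$. Their associated permutations are $(\alpha^2,\alpha^2,\alpha)$ and $(\alpha,\alpha^2,\alpha^2)$. By Lemma \ref{unique}, $\alpha=\id$ and the two unitaries are proportional.

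Let $u$ be given by Theorem \ref{cocycle}, and put $Q_v=uM_vu^*$. Then $\Delta(Q_v)\subset Q_v\bt Q_v$. For $m\in Q_v$ and $s\in\La$, applying $\tau(U_s^*\,\cdot)\otimes\id$ to $\Delta(m)$ gives $\tau(U_s^*m)U_s\in Q_v$. Hence $Q_v=L(\La_v)$, where $\La_v=\{s\in\La:U_s\in Q_v\}$.

The subgroups $\La_v$ generate $\La$, and $\La_v$ commutes with $\La_w$ when $v\sim w$. So $\La$ is a quotient of their graph product over $\cG$. Let $s_1\cdots s_n$ be a non-empty reduced word in that graph product, with $s_i\in\La_{v_i}$. The elements $u^*U_{s_i}u\in M_{v_i}$ have trace zero. By the normal form theorem in $\G$, so does their product. Thus $s_1\cdots s_n\ne1$ in $\La$, and the quotient map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
A group $\La_v$ admits a trace preserving isomorphism $L(\La_v)\cong L(\mathbb Z)$ exactly when it is countably infinite and abelian. So the first assertion follows from Theorem \ref{A} and the remark after it. For the second, Theorem \ref{A} gives $L(\La_v)\cong L(\G_v)$, and hence $\La_v\cong\G_v$, for every $v$.
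\end{proof}

\subsection{Reduced C$^*$-algebras of right-angled Artin groups}
Once $\La$ is known to be a graph product of abelian groups, K-theory identifies its vertex groups. We use the following facts. Graph products of countable abelian groups have the Haagerup property \cite{AD13}, so they satisfy the Baum--Connes conjecture \cite{HK01}. If such a group $K$ is torsion-free, then $C^*_r(K)$ has no non-trivial projections, and $K_*(C^*_r(K))\cong K_*(BK)$, the compactly supported K-homology of the classifying space. By the Chern character, the total rank of these groups is $\dim H_*(K;\mathbb Q)$.

\begin{proof}[Proof of Corollary \ref{C}]
Put $\G=A_\cG$. In the splitting of $\G$ at $a$, the edge group has infinite index in both vertex groups. An amenable normal subgroup of $\G$ therefore acts trivially on every $\mathcal T_a$, so it lies in $\bigcap_a\G_{\lk(a)}=\{1\}$. By \cite{BKKO17}, $C^*_r(\G)$ has a unique trace. Hence an isomorphism $C^*_r(\La)\cong C^*_r(\G)$ extends to the von Neumann algebras. By Corollary \ref{B}, $\La$ is a graph product over $\cG$ of infinite abelian groups $\La_v$. It is torsion-free, since $C^*_r(\La)$ has no non-trivial projections. Let $r_v\in\{1,2,\dots,\infty\}$ be the rank of $\La_v$.

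For each clique $S\subset V$, including the empty one, consider the subspace $\bigotimes_{v\in S}\tilde H_*(\La_v;\mathbb Q)$ of $H_*(\La_S;\mathbb Q)\subset H_*(\La;\mathbb Q)$. The retraction $\La\to\La_T$ fixes this subspace if $S\subset T$ and kills it otherwise. So these subspaces are independent, and
\[
\dim H_*(\La;\mathbb Q)\ge\sum_{S\text{ clique}}\ \prod_{v\in S}(2^{r_v}-1).
\]
On the other hand, the Salvetti complex is a classifying space for $\G$ with one cell for each clique. Thus $K_*(C^*_r(\G))$ is finitely generated, and its rank is at most the number of cliques. This forces $r_v=1$ for all $v$.

Each $\La_v$ is now an increasing union of infinite cyclic groups, so $K_1(B\La_v)\cong\La_v$. As $\La_v$ is a retract of $\La$, this group is a direct summand of the finitely generated group $K_1(B\La)$. Hence $\La_v\cong\mathbb Z$ for all $v$, and $\La\cong A_\cG$.
\end{proof}

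\begin{thebibliography}{BKKO17}

\bibitem[AD13]{AD13} Y. Antol\'in and D. Dreesen, \emph{The Haagerup property is stable under graph products}, arXiv:1305.6748.

\bibitem[ACF26]{ACF26} J. F. Ariza Mej\'ia, I. Chifan and A. Fern\'andez Quero, \emph{Non-amenable C$^*$-superrigid groups that are not W$^*$-superrigid}, arXiv:2602.05290.

\bibitem[BKS08]{BKS08} M. Bestvina, B. Kleiner and M. Sageev, \emph{The asymptotic geometry of right-angled Artin groups, I}, Geom. Topol. 12 (2008).

\bibitem[Bi03]{Bi03} J. Bichon, \emph{Quantum automorphism groups of finite graphs}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[BCC24]{BCC24} M. Borst, M. Caspers and E. Chen, \emph{Rigid graph products}, arXiv:2408.06171.

\bibitem[BKKO17]{BKKO17} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{C$^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES 126 (2017).

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

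\bibitem[CF17]{CF17} M. Caspers and P. Fima, \emph{Graph products of operator algebras}, J. Noncommut. Geom. 11 (2017).

\bibitem[ChF12]{CF12} R. Charney and M. Farber, \emph{Random groups arising as graph products}, Algebr. Geom. Topol. 12 (2012).

\bibitem[CDD23]{CDD23} I. Chifan, M. Davis and D. Drimbe, \emph{Rigidity for von Neumann algebras of graph product groups II. Superrigidity results}, arXiv:2304.05500.

\bibitem[CdSS16]{CdSS16} I. Chifan, R. de Santiago and T. Sinclair, \emph{W$^*$-rigidity for the von Neumann algebras of products of hyperbolic groups}, Geom. Funct. Anal. 26 (2016).

\bibitem[CI18]{CI18} I. Chifan and A. Ioana, \emph{Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. 329 (2018).

\bibitem[CIOS23]{CIOS23} I. Chifan, A. Ioana, D. Osin and B. Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. 198 (2023).

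\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem[DHI19]{DHI19} D. Drimbe, D. Hoff and A. Ioana, \emph{Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. 757 (2019).

\bibitem[DV25]{DV25} D. Drimbe and S. Vaes, \emph{W$^*$-correlations of II$_1$ factors and rigidity of tensor products and graph products}, arXiv:2507.04691.

\bibitem[Dy93]{Dy93} K. Dykema, \emph{Free products of hyperfinite von Neumann algebras and free dimension}, Duke Math. J. 69 (1993).

\bibitem[Gr90]{Gr90} E. Green, \emph{Graph products of groups}, PhD thesis, University of Leeds, 1990.

\bibitem[HK01]{HK01} N. Higson and G. Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem[HH22]{HH22} C. Horbez and J. Huang, \emph{Measure equivalence classification of transvection-free right-angled Artin groups}, J. \'Ec. polytech. Math. 9 (2022).

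\bibitem[HI25]{HI25} C. Horbez and A. Ioana, \emph{Rigidity for graph product von Neumann algebras}, arXiv:2508.03662.

\bibitem[Hu17]{Hu17} J. Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. 21 (2017).

\bibitem[Io12]{Io12} A. Ioana, \emph{Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors}, Geom. Funct. Anal. 22 (2012).

\bibitem[IPV13]{IPV13} A. Ioana, S. Popa and S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. 178 (2013).

\bibitem[KK13]{KK13} S. Kim and T. Koberda, \emph{Embedability between right-angled Artin groups}, Geom. Topol. 17 (2013).

\bibitem[La95]{La95} M. Laurence, \emph{A generating set for the automorphism group of a graph group}, J. London Math. Soc. 52 (1995).

\bibitem[OP10]{OP10} N. Ozawa and S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).

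\bibitem[Po06]{Po06} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem[Sa09]{Sa09} H. Sako, \emph{Measure equivalence rigidity and bi-exactness of groups}, J. Funct. Anal. 257 (2009).

\bibitem[Va13]{Va13} S. Vaes, \emph{One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor}, Math. Ann. 355 (2013).

\bibitem[Va14]{Va14} S. Vaes, \emph{Normalizers inside amalgamated free product von Neumann algebras}, Publ. Res. Inst. Math. Sci. 50 (2014).

\end{thebibliography}

\end{document}
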